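\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{thm}
\def\CM{\operatorname{\mathsf{CM}}}
\def\lCM{\operatorname{\underline{\mathsf{CM}}}}
\def\Db{\mathsf{D}^b}
\def\Ds{\mathsf{D}_{\mathsf{sg}}}
\def\perf{\operatorname{\mathsf{perf}}}
\def\add{\operatorname{\mathsf{add}}}
\def\Hom{\operatorname{\mathsf{Hom}}}
\def\RHom{\operatorname{\mathsf{RHom}}}
\def\sHom{\mathsf{R}\mathcal{H}om}
\def\RG{\mathsf{R}\Gamma}
\def\Ext{\operatorname{\mathsf{Ext}}}
\def\Spec{\operatorname{\mathsf{Spec}}}
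\def\Sing{\operatorname{\mathsf{Sing}}}
\def\radi{\operatorname{\mathsf{radius}}}
\def\HH{\mathsf{HH}}
\def\HC{\mathsf{HC}^-}
\def\Ki{K^{\mathsf{inf}}}
\def\ch{\operatorname{\mathsf{ch}}}
\def\Tr{\operatorname{\mathsf{Tr}}}
\def\gr{\operatorname{\mathsf{gr}}}
\def\DR{\operatorname{\mathsf{DR}}}
\def\DB{\underline{\Omega}}
\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}\def\LL{\mathbb{L}}\def\Se{\mathbb{S}}
\def\Qb{\overline{\mathbb{Q}}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}\def\cV{\mathcal{V}}
\def\m{\mathfrak{m}}\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}\def\q{\mathfrak{q}}

\begin{document}
\title[Cohen--Macaulay modules over a complete intersection]{The dimension of the category of Cohen--Macaulay modules over a complete intersection}
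\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a singular complete intersection over the complex numbers, of dimension $d$ and codimension $c$, with minimal exponent $\alpha$.
It is proved that the Rouquier dimension of the singularity category of $R$, and the dimension and radius of the category of maximal Cohen--Macaulay $R$-modules in the sense of Dao and Takahashi, all equal $\lfloor d+2c-1-2\alpha\rfloor$.
The singular locus is arbitrary, and $R$ need not be reduced.
As an application, $R$ has $k$-rational singularities if and only if this dimension is at most $d-2k-2$.
The dimension of the singularity category is also determined for every singular divisor in a smooth variety that is projective over an affine variety.
The proofs compare ghost morphisms with Hochschild classes on blow-ups, by means of infinitesimal $K$-theory and mixed Hodge modules.
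\end{abstract}
\maketitle

\section{Introduction}

Rouquier \cite{R}, building on work of Bondal and Van den Bergh \cite{BV}, attached to each triangulated category a dimension, which counts the cones needed to reach all objects from a single one.
For the singularity category of a commutative ring, this number is now known to be finite in great generality \cite{Ao,IT}.
Much less is known about its value.
For a local complete intersection of codimension $c$ it is at least $c-1$, by Bergh, Iyengar, Krause and Oppermann \cite{BIKO}; related lower bounds are given in \cite{Mi,Ol,Op}.
For isolated singularities, Ballard, Favero and Katzarkov \cite{BFK} and Dao and Takahashi \cite{DT2} gave upper bounds involving Loewy lengths.
These lower and upper bounds are in general far apart.

Dao and Takahashi \cite{DT} introduced the corresponding invariant for subcategories of modules, and studied it for the category $\CM(R)$ of maximal Cohen--Macaulay modules.
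Under suitable hypotheses they found the value $0$ for rings of finite representation type, at most $1$ for rational surface singularities, and $1$ for hypersurfaces of countable representation type.
They took this as evidence that mild singularities have small dimension.
This leaves two questions: what is the dimension, and which property of the singularity does it measure?

The minimal exponent of a hypersurface, due to Saito \cite{S2}, is the negative of the largest root of its reduced Bernstein--Sato polynomial.
It refines the log canonical threshold.
Chen, Dirks, Musta\c{t}\u{a} and Olano \cite{CDMO} extended it to complete intersections: the minimal exponent of $Q/(f_1,\dots,f_c)$ equals that of the hypersurface $\sum t_if_i=0$ in $\PP^{c-1}\times\Spec Q$.

In this paper we answer both questions for complex complete intersections, in terms of the minimal exponent.
Denote by $\lCM(R)$ the stable category of $\CM(R)$.
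Our first main result is the following.

\begin{thm}\label{1.1}
Let $Q$ be a smooth finitely generated $\CC$-domain, and let $f_1,\dots,f_c$ be a regular sequence in $Q$.
Let $R$ be $Q/(f_1,\dots,f_c)$, or its localization or completion at a maximal ideal.
Suppose that $R$ is not regular.
Let $d=\dim R$, and let $\alpha$ be the minimal exponent, taken at the maximal ideal in the local cases.
Then
$$
\dim\lCM(R)=\radi\CM(R)=\dim\CM(R)=\lfloor d+2c-1-2\alpha\rfloor.
$$
\end{thm}

The generator we produce needs no syzygies: direct sums, direct summands and the stated number of extensions suffice.
The number $\alpha-c$ detects the higher rational singularities of Friedman and Laza \cite{CDM,MP2}, where $0$-rational means rational.
Thus the expectation of Dao and Takahashi holds for complete intersections, and so does its converse.

\begin{cor}\label{1.2}
Let $R$ be as in Theorem \ref{1.1} and essentially of finite type over $\CC$.
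For each integer $k\ge0$, the ring $R$ has $k$-rational singularities if and only if $\dim\CM(R)\le d-2k-2$.
\end{cor}

The formula is often easy to evaluate.
For example, it gives $n^2-4$ for the generic $n\times n$ determinant, and $\lfloor 2c-1-2\sum1/e_i\rfloor$ for $\CC[x_1,\dots,x_c]/(x_1^{e_1},\dots,x_c^{e_c})$ with all $e_i\ge2$.

When the embedding codimension is at least two, the hypersurface $\sum t_if_i=0$ is not affine and has nonisolated singularities, even if $R$ is an isolated singularity.
So Theorem \ref{1.1} rests on a global statement with no hypothesis on the singular locus, which is our second main result.
Denote by $\Ds(Z)$ the singularity category of a scheme $Z$.

\begin{thm}\label{1.3}
Let $X$ be a smooth complex variety of dimension $N$ which is projective over an affine variety.
Let $Z\subset X$ be a singular effective divisor with minimal exponent $\alpha$.
Then $\dim\Ds(Z)=\lfloor N-2\alpha\rfloor$.
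\end{thm}

Let us indicate the method and its sources.
For the upper bound, we represent the Serre trace of $\Ds(Z)$ by a Hochschild class on a resolution of singularities.
We show that this class can be written using finitely many objects and only morphisms of nonpositive degree, and these objects give the generator.
The argument uses the $t$-structure on the acyclic objects of a stable hull \cite{Kl,RSW}, a vanishing theorem of Kirstein and Kremer \cite{KK}, and descent for infinitesimal $K$-theory \cite{CHSW,LT}.
The last of these has been used by Shen \cite{Sh} to relate $K$-regularity to higher Du Bois singularities.
For the lower bound, we extend a Hochschild class from a punctured spectrum to a blow-up of the closed point, and realize it by a self-extension of a vector bundle.
Killing classes on blow-ups is modelled on an idea of Kerz and Strunk \cite{KS}.
Characteristic zero is used throughout.

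The paper is organized as follows.
Section 2 fixes notation and collects the facts we need on minimal exponents.
Section 3 contains the $K$-theoretic results, and Section 4 proves the upper bound.
Section 5 contains the Hodge-theoretic results, and Section 6 proves the lower bound.
The theorems above are deduced in Section 7.

\section{Preliminaries}

This section collects definitions and known results.

\begin{conv}\label{conv}
(1) Functors between derived categories are derived.
We write $\Db(Z)$ for the bounded derived category of coherent sheaves and $\perf Z$ for the perfect complexes, and set $\Ds(Z)=\Db(Z)/\perf Z$.
A morphism of $\Db(Z)$ vanishes in $\Ds(Z)$ exactly when it factors through a perfect complex.
For a closed subset $W$, a subscript $W$ indicates support in $W$.
The functor $\Db_W(Z)/\perf_WZ\to\Ds(Z)$ is fully faithful \cite{O3}.\\
(2) Let $Z$ be Gorenstein of finite dimension and projective over a noetherian ring $A$.
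For $M,M'\in\Db(Z)$, the map $\Hom_{\Db(Z)}(M,M'[i])\to\Hom_{\Ds(Z)}(M,M'[i])$ is bijective for $i\gg0$, and the morphism groups of $\Ds(Z)$ are finitely generated $A$-modules; see \cite{O1}.
If $Z=\Spec R$, then $\Ds(R)\cong\lCM(R)$, and morphisms are computed by complete resolutions \cite{B}.
For a local hypersurface these are $2$-periodic.
\end{conv}

\begin{dfn}
Let $\cT$ be a triangulated category and $G\in\cT$.\\
(1) Set $|G|_1=\add G$.
Let $|G|_{n+1}$ consist of the direct summands of objects $M$ that fit in a triangle $M'\to M\to M''\to M'[1]$ with $M'\in|G|_n$ and $M''\in\add G$.
Allowing all shifts of $G$ defines $\langle G\rangle_n$.
The {\em dimension} of $\cT$ is the least $n$ such that $\cT=\langle G\rangle_{n+1}$ for some $G$.\\
(2) For a module $G$ one defines $[G]_n$ in the same way, using short exact sequences and starting from $G$, its syzygies and the projective modules.
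The {\em dimension} (respectively, {\em radius}) of $\CM(R)$ is the least $n$ such that $\CM(R)$ equals (respectively, is contained in) $[G]_{n+1}$ for some module $G$; see \cite{DT}.\\
(3) An exact functor $\cT\to\cT'$ is {\em dense} if each object of $\cT'$ is a direct summand of an object in its image.
An equality $\cT=|G|_n$ or $\cT=\langle G\rangle_n$ then passes to $\cT'$.\\
(4) A morphism $\theta$ is a {\em $G$-ghost} if $\Hom(G[i],\theta)=0$ for all $i\in\ZZ$.
By the ghost lemma \cite{R}, if a composite of $n$ $G$-ghosts is nonzero, then $\cT\ne\langle G\rangle_n$.
\end{dfn}

\begin{rem}\label{min}
Let $Z$ be an effective divisor in a smooth complex variety $X$ of dimension $N$.
The minimal exponent $\alpha_z(Z)$ at a closed point $z\in Z$ is finite exactly when $z$ is singular.
Set $\alpha(Z)=\min_z\alpha_z(Z)$, and let $p\ge0$ be an integer.\\
(1) The function $\alpha_z(Z)$ takes finitely many values, and the sets $\{\alpha_z\le a\}$ are closed.
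If $Z$ is singular, then $2\alpha(Z)$ is at most the codimension of $\Sing Z$ in $X$ \cite{MP1}.\\
(2) Minimal exponents are unchanged by smooth pullback.
They are also unchanged by restriction to a submanifold transversal to a Whitney stratification, such as a general fibre of a morphism, because the filtered $V$-filtration commutes with such restrictions \cite{DMST}.
Adding the square of a new variable to the equation increases them by $1/2$ \cite{S2}.\\
(3) Let $\pi:Y\to Z$ be a {\em strong log resolution}, that is, a projective resolution which is an isomorphism off $\Sing Z$ and for which $E=\pi^{-1}(\Sing Z)_{\rm red}$ is a simple normal crossing divisor.
One has $\alpha(Z)>p+1$ if and only if $Z$ is reduced and $\Omega_Z^i\to\pi_*\Omega_Y^i(\log E)$ is an isomorphism for all $i\le p$ \cite[Theorem E]{MP2}.\\
(4) The module $\cM=\cO_X(*Z)/\cO_X$ underlies a mixed Hodge module.
Its Hodge filtration satisfies $F_i\cM\subseteq P_i:=\cO_X((i+1)Z)/\cO_X$.
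Equality holds for all $i\le p$ if and only if $\alpha(Z)\ge p+1$, and $F_pW_{N+1}\cM=P_p$ if and only if $\alpha(Z)>p+1$.
These results are due to Saito, Musta\c{t}\u{a}, Popa and Olano; see \cite[Sections 1 and 2]{CDM}.\\
(5) The derived exterior power $\LL_Z^p$ of the cotangent complex is the Koszul complex
$$
\cO_Z(-pZ)\to\Omega_X^1\otimes\cO_Z(-(p-1)Z)\to\cdots\to\Omega_X^p\otimes\cO_Z
$$
in degrees $-p,\dots,0$.
If $\alpha(Z)>p+\frac12$, then $\Sing Z$ has codimension at least $2p+1$ in $Z$ by (1).
Counting depths shows that $\LL_Z^p\cong\Omega_Z^p$ and that this sheaf is reflexive.
\end{rem}

The next lemma is a global form of Kn\"orrer's argument \cite{Kn}.

\begin{lem}\label{kn}
Let $X$ be a regular $\QQ$-scheme of finite dimension and $\cL$ a line bundle on $X$.
Let $Z$ be the divisor of a section $w$ of $\cL^2$.
Let $Z^\sharp$ be the divisor $w+y^2=0$ in the total space of $\cL$, and let $i:Z\to Z^\sharp$ be the inclusion of $y=0$.
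Then $i_*:\Ds(Z)\to\Ds(Z^\sharp)$ and $i^*:\Ds(Z^\sharp)\to\Ds(Z)$ are dense.
\end{lem}

\begin{proof}
Let $\rho:Z^\sharp\to X$ be the double cover.
For $M\in\Db(Z^\sharp)$, the map $2y:M\otimes\cL^{-1}\to M$ factors through $\rho^*\rho_*M$, which is perfect.
Hence $M$ is a direct summand of the cone $i_*i^*M$ in $\Ds(Z^\sharp)$.

For $M\in\Db(Z)$ there is a triangle $i^*i_*M\to M\to M\otimes\cL^{-1}[2]$.
Its second map is the obstruction to extending $M$ to the subscheme $y^2=0$ of $Z^\sharp$.
That subscheme retracts onto $Z$, so the obstruction vanishes.
\end{proof}

\section{Hochschild classes and infinitesimal $K$-theory}

In this section we prove two results on Hochschild classes, one for each bound.
Triangulated categories are taken with their standard dg enhancements.

\begin{nota}\label{hh}
(1) Hochschild homology is taken over $\QQ$ unless another field is indicated.
For a dg category $\cC$ with an autoequivalence $\sigma$, let $\HH(\cC,\sigma)$ be the Hochschild complex with coefficients in the bimodule $\cC(-,\sigma-)$.
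An exact sequence of dg categories compatible with $\sigma$ gives a long exact sequence, whose boundary map is denoted by $\partial$.
A morphism $\varphi:M\to\sigma M[m]$ has a class $\ch\varphi\in\HH_{-m}(\cC,\sigma)$.
Up to sign, this class is invariant under cyclic permutation of composites and compatible with the action of Hochschild cohomology.\\
(2) For a noetherian $\QQ$-scheme $Y$, a closed subset $W$ and a line bundle $\cN$, one has
$$
\HH(\perf_WY,-\otimes\cN)\cong\textstyle\bigoplus_i\RG_W(Y,\LL_Y^i\otimes\cN)[i],
$$
compatibly with pullbacks and products.
The same holds over any base field of characteristic zero, and $\ch$ is given by the exponential of the Atiyah class \cite{BF,Ke}.
We write $\HH(Y)$ for $\HH(\perf Y)$.\\
(3) Let $\Ki$ be the fibre of the Chern character from rational nonconnective $K$-theory to negative cyclic homology $\HC$.
It is a localizing invariant.
On $\QQ$-schemes it is invariant under nilpotent thickenings \cite{G}, and it takes abstract blow-up squares to cartesian squares \cite{CHSW,LT}.
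\end{nota}

Let $\cC[\sigma]$ be the dg category with the objects of $\cC$ and the morphism complexes $\bigoplus_{n\ge0}\cC(M,\sigma^nM')$.
This construction preserves exact sequences.
For $\cC=\perf Y$ and $\sigma=-\otimes\cN$, it is Morita equivalent to $\perf(\Spec_Y\bigoplus_{n\ge0}\cN^n)$.
The Hochschild complex of $\cC[\sigma]$ is graded by $n$, and its part of weight one is the mixed complex freely generated by $\HH(\cC,\sigma)$.
Hence $\HH_j(\cC,\sigma)$ is the weight one summand of $\HC_{j+1}(\cC[\sigma])$, and the connecting map to $\Ki$ gives a natural map
$$
\delta:\HH_j(\cC,\sigma)\to\Ki_j(\cC[\sigma]).
$$

The {\em connective cover} $\tau_{\le0}\cT$ of a pretriangulated dg category $\cT$ has the same objects as $\cT$, with morphism complexes truncated to cohomological degrees $\le0$.
The first assertion below is known \cite{Kl,RSW}; we include the short proof.

\begin{lem}\label{heart}
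Let $\cT$ be a pretriangulated dg category with an autoequivalence $\sigma$, and put $\cP=\tau_{\le0}\cT$.
\begin{enumerate}[\rm(1)]
\item
There is an exact sequence $\cK\to\perf\cP\to\perf\cT$ in which $\cK$ has a bounded $t$-structure preserved by $\sigma$.
\item
The map $\delta:\HH_j(\cK,\sigma)\to\Ki_j(\cK[\sigma])$ is injective for $j\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The finitely presented $H^0\cT$-modules are closed under kernels, cokernels and extensions, since $H^0\cT$ is triangulated.
Let $\cK$ consist of the $\cP$-modules with bounded and finitely presented cohomology.
It inherits the standard $t$-structure.
For a triangle $M'\to M\to M''$ in $\cT$, the total cofibre of $\cP(-,M')\to\cP(-,M)\to\cP(-,M'')$ is the cokernel of $H^0\cT(-,M)\to H^0\cT(-,M'')$, placed in degree zero.
So the objects of $\cK$ are perfect and vanish in $\perf\cT$.
By adjunction, the $\cP$-module $\cT(-,M)$ is right orthogonal to $\cK$.
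The cone of $\cP(-,M)\to\cT(-,M)$ is the colimit of its bounded truncations, which lie in $\cK$.
Hence $\cT(-,M)$ is the localization of $\cP(-,M)$ away from $\cK$, and the quotient by $\cK$ has the morphism complexes of $\cT$.

(2) Kirstein and Kremer prove that, in the presence of a bounded $t$-structure preserved by $\sigma$, the map $K_n(\cK)\to K_n(\cK[\sigma])$ is bijective for $n\ge0$ \cite[Theorem B and Corollary C]{KK}.
So the image of $K_{j+1}(\cK[\sigma])\otimes\QQ$ in $\HC_{j+1}(\cK[\sigma])$ has weight zero.
It therefore meets the weight one summand trivially.
\end{proof}

\begin{prop}\label{lift}
Let $Z$ be a complex variety with rational singularities, $\pi:(Y,E)\to Z$ a strong log resolution, and $\sigma$ the tensor product with a line bundle on $Z$.
Let $\HH(Y,E;\sigma)$ be the total fibre of the cube $I\mapsto\HH(E_I,\sigma)$, where $E_I$ runs through the intersections of components of $E$ and $E_\emptyset=Y$.
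For $j\ge1$, the image of
$$
\HH_j(Y,E;\sigma)\to\HH_j(Y,\sigma)\xrightarrow{\pi_*}\HH_j(\Ds(Z),\sigma)
$$
is contained in the image of $\HH_j(\tau_{\le0}\Ds(Z),\sigma)$.
\end{prop}

\begin{proof}
Put $F=\Ki((-)[\sigma])$.
On $Z$-schemes this is $\Ki$ of the total space of a line bundle, so it satisfies descent for abstract blow-ups.
Hence the total fibre of the cube $F(E_I)$ is the fibre of $F(Y)\to F(E)$, and this is the fibre of $F(Z)\to F(\Sing Z)$.
Thus, if $\Gamma\in\HH_j(Y,\sigma)$ comes from $\HH_j(Y,E;\sigma)$, then $\delta\Gamma=\pi^*x$ for some $x\in F_j(Z)$.

As $\pi_*\cO_Y=\cO_Z$, the functor $\pi_*\pi^*:\perf Z\to\Ds(Z)$ is zero.
So $\delta\pi_*\Gamma=0$.
For the boundary map of the sequence in Lemma \ref{heart}(1), with $\cT=\Ds(Z)$, we get $\delta\partial\pi_*\Gamma=0$.
Lemma \ref{heart}(2) gives $\partial\pi_*\Gamma=0$, which is the assertion.
\end{proof}

Our second result says that Hochschild classes of negative degree on a scheme come from vector bundles.

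\begin{prop}\label{real}
Let $Y$ be a noetherian $\QQ$-scheme with an ample line bundle, and let $m\ge1$.
Every $\beta\in\HH_{-m}(Y)$ equals $\ch\varphi$ for some vector bundle $\cE$ and some $\varphi\in\Ext_Y^m(\cE,\cE)$.
\end{prop}

\begin{proof}
First let $m=1$, and put $Y[\epsilon]=Y\otimes\QQ[\epsilon]/(\epsilon^2)$.
As above, $\HH_{-1}(Y)$ is the weight one summand of $\HC_0(Y[\epsilon])$.
The element given by $\beta$ restricts to zero on $Y$, so it vanishes in $\Ki_{-1}(Y[\epsilon])=\Ki_{-1}(Y)$.
It is therefore the Chern character of $\sum c_i[\cE_i]$, for some $c_i\in\QQ$ and vector bundles $\cE_i$ on $Y[\epsilon]$.
Pass to Hochschild homology and contract with $\partial/\partial\epsilon$.
This gives $\beta=\pm\sum c_i\ch\kappa_i$, where $\kappa_i$ is the Kodaira--Spencer class of $\cE_i$.
Take $\cE=\bigoplus\cE_i|_Y$ and $\varphi=\pm\bigoplus c_i\kappa_i$.

Now let $m>1$.
By induction, $\beta\,dt\in\HH_{1-m}(Y[t])$ equals $\ch\varphi'$ for a self-extension $\varphi'$ of a vector bundle on $Y[t]$.
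Contracting with $\partial/\partial t$ gives $\beta=\pm\ch(\kappa\varphi')$, where $\kappa$ is the Kodaira--Spencer class in the direction $t$.
It remains to restrict to $t=0$.
\end{proof}

\section{Upper bounds for dimensions}

The aim of this section is to construct a generator.
We keep the following notation throughout the section.

\begin{nota}
Let $Z$ be a $d$-dimensional divisor in a smooth complex variety, and assume that $Z$ is projective over a finitely generated $\CC$-algebra $A$.
Let $p\ge0$ be an integer such that
$$
\alpha(Z)>p+1\quad\text{and}\quad m:=d-1-2p\ge1.
$$
Then $Z$ is normal, and we may assume that it is irreducible.
Put
$$
\cT=\Ds(Z),\quad L=\cO_Z(Z),\quad\cN=\omega_Z\otimes L^p,\quad\sigma=-\otimes\cN^{-1},\quad\Se=-\otimes\omega_Z[d].
$$
Let $W$ denote the fibre of $Z$ over a maximal ideal of $A$, and put $\cT_W=\Db_W(Z)/\perf_WZ$.
Let
$$
\Tr:\HH_0(\perf_WZ,\Se)\to H_W^d(Z,\omega_Z)\to\CC
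$$
be the projection to the summand $i=0$ in Notation \ref{hh}(2), followed by the trace of Grothendieck duality.
On classes $\ch\varphi$ it is the usual Serre trace.
Serre duality $\Hom(M',\Se M)\cong\Hom(M,M')^*$ holds in $\Db(Z)$ whenever one of $M,M'$ is perfect and one of them is supported on $W$.
\end{nota}

The next lemma is a version in Hochschild homology of Amiot's duality for Verdier quotients \cite{Am}.

\begin{lem}\label{dual}
Let $M\in\cT_W$, and let $a:M\to M'$ be a nonzero morphism in $\cT$.
Then there exists $b:M'\to\Se M[-1]$ in $\cT$ such that $\Tr\partial\ch(ba)\ne0$.
Here $\ch(ba)\in\HH_1(\cT_W,\Se)$.
\end{lem}

\begin{proof}
We begin with a formula for $\partial$.

\begin{claim*}
Let $P\xrightarrow{\iota}M\xrightarrow{s}M_1$ be a triangle in $\Db_W(Z)$ with $P$ perfect.
Let $f:M\to\Se M_1[-1]$ be a morphism, and let $\psi:M\to\Se M[-1]$ be the morphism of $\cT_W$ obtained by inverting $s$.
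Then $\partial\ch\psi$ is a nonzero rational multiple of the class of $P\to M\to\Se M_1[-1]\to\Se P$.
\end{claim*}

Indeed, in the category $\Db_W(Z)[\Se[-1]]$ the maps $s$ and $f$ are morphisms $M\to M_1$ of weights $0$ and $1$.
They define an exact functor from the derived category $\perf\PP^1_\QQ$ of the Kronecker quiver.
It sends $\cO,\cO(1),\cO_\infty$ to $M,M_1,P[1]$, and the coordinate $x=f/s$ of $\mathbb{A}^1$ to $\psi$.
The weight one part of $\HH_{-1}(\perf_\infty\PP^1)=H^1_\infty(\cO)$ is one-dimensional.
It is spanned by $\partial\ch x$, and also by the class of the generator of $\Ext^1(\cO_\infty,\cO_\infty)$.
The claim follows by naturality.

Replacing $M'$ by an isomorphic object of $\cT$, we may assume that $a$ is a morphism of $\Db(Z)$.
Choose a linear form $\ell$ on $\Hom_{\Db(Z)}(M,M')$ with $\ell(a)\ne0$ that kills all maps factoring through perfect complexes.
Choose $\iota:P\to M$ with $P\in\perf_WZ$ whose cone has cohomology only in very negative degrees.
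Then $\Hom(M,M')=\Hom(P,M')$, so $\ell$ corresponds to a morphism $e:M'\to\Se P$.

We show that $\Se\iota\circ e=0$.
Choose similarly a perfect approximation $\iota':P'\to M'$, so that $\Hom(M',\Se M)=\Hom(P',\Se M)=\Hom(M,P')^*$.
By cyclicity of the trace, the pairing of $\Se\iota\circ e\circ\iota'$ with $h:M\to P'$ is $\ell(\iota'h)$, which is zero.

Hence $e$ lifts to $f':M'\to\Se M_1[-1]$, where $M_1$ is the cone of $\iota$.
Let $b$ be the resulting morphism of $\cT$.
By the claim, applied to $f=f'a$, the number $\Tr\partial\ch(ba)$ is a nonzero multiple of $\Tr\ch(ea\iota)=\ell(a)$.
\end{proof}

The projection $u:\LL_{Z/\CC}\to L^{-1}[1]$ acts on each $M\in\Db(Z)$ through the Atiyah class.
The cone of $u:M\to M\otimes L^{-1}[2]$ is, up to shift, the restriction to $Z$ of the direct image of $M$ on the ambient variety, so it is perfect.
The class $v=\bigwedge^pu:\LL^p_{Z/\CC}\to L^{-p}[p]$ acts as a nonzero multiple of $u^p$.
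Thus $v$ gives a natural transformation
$$
v:\sigma^{-1}[m]\to\Se[-1],
$$
which is invertible on $\cT$.

Write $P^\vee=\sHom(P,\cO_Z)$.
The bifunctor $(P,M)\mapsto\RHom(P^\vee,M)$ on $\Db(Z)$ is covariant in both variables, and it takes the same value on $(\sigma P,M)$ and $(P,\sigma M)$.
It equals $\RG(P\otimes M)$ if $P$ or $M$ is perfect.
We denote by $\langle-,-\rangle$ the pairings it induces in Hochschild homology.

\begin{lem}\label{gamma}
There are an integer $h\ge0$, a nonzero form $\eta\in\Omega^h_{\CC/\QQ}=\HH_h(\CC)$ and a class $\Theta\in\HH_{m+1+h}(\Db(Z),\sigma)$ with the following properties.
\begin{enumerate}[\rm(1)]
\item
For every $W$ and every $x\in\HH_{-m-1}(\perf_WZ,\sigma^{-1})$, one has $\langle\Theta,x\rangle=\pm\Tr(vx)\,\eta$.
\item
The image of $\Theta$ in $\HH_{m+1+h}(\cT,\sigma)$ comes from $\tau_{\le0}\cT$.
\end{enumerate}
\end{lem}

\begin{proof}
We first work $\CC$-linearly.
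Let $\pi:(Y,E)\to Z$ be a strong log resolution.
By Remark \ref{min}(3) and (5), we have $\LL_Z^p\cong\pi_*\Omega_Y^p(\log E)$.
So, by Grothendieck duality, $v$ corresponds to a morphism $\Omega_Y^p(\log E)\to\omega_Y\otimes\pi^*\cN^{-1}[p]$.
This is a class
$$
\gamma\in H^p(Y,\Omega_Y^{d-p}(\log E)(-E)\otimes\pi^*\cN^{-1}),
$$
and it satisfies $\Tr(vx)=\pm\int_Y\gamma\wedge\pi^*x$.
Here $\int_Y$ is the trace of the component in $H^d_{\pi^{-1}W}(Y,\omega_Y)$.

Let $\overline Y$ be a smooth projective compactification of $Y$.
The functor $\RG$ induces a linear form on $\HH_0(\overline Y/\CC)=\bigoplus H^i(\overline Y,\Omega^i)$.
By Serre duality it is $y\mapsto\int t\wedge y$ for some $t$ in this algebra.
The constant term of $t$ is nonzero, because the structure sheaf of a point has Euler characteristic one.
So $t$ is invertible.
Put $\Gamma=\gamma\wedge t^{-1}$.
The projection formula gives $\langle\pi_*\Gamma,x\rangle=\pm\Tr(vx)$.
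The sheaf $\Omega_Y^i(\log E)(-E)$ is the total fibre of the cube $\Omega_{E_I}^i$.
Hence $\Gamma$ belongs to the $\CC$-linear version of $\HH_{m+1}(Y,E;\sigma)$.

It remains to pass to the base field $\QQ$.
All the data, including $\Gamma$, are defined over a finitely generated subfield $k_0$ of $\CC$.
So $\Gamma$ lifts to the $k_0$-linear version of $\HH_{m+1}(Y,E;\sigma)$.
Let $h$ be the transcendence degree of $k_0$, and let $\eta$ generate $\Omega^h_{k_0/\QQ}$.
This is the top homology of $\HH(k_0)$, so $\eta$ defines an $\HH(k_0)$-linear map $k_0[h]\to\HH(k_0)$.
For $k_0$-linear categories it induces a natural map
$$
\eta:\HH(\cC/k_0,\sigma)[h]=\HH(\cC,\sigma)\otimes_{\HH(k_0)}k_0[h]\to\HH(\cC,\sigma),
$$
which commutes with external products by $\QQ$-linear classes.
Put $\Theta=\pi_*(\eta\Gamma)$.
Property (1) holds since $\HH_0(\CC/k_0)=\CC$, and (2) is Proposition \ref{lift}.
\end{proof}

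\begin{prop}\label{upper}
There exists $G\in\Ds(Z)$ with $\Ds(Z)=|G|_m$.
The same holds for $Z\otimes_A\widehat A$, where $\widehat A$ is the completion of $A$ at a maximal ideal.
\end{prop}

\begin{proof}
A Hochschild cycle involves finitely many objects.
So by Lemma \ref{gamma}(2) there exists $P\in\cT$ such that the image of $\Theta$ in $\HH(\cT,\sigma)$ comes from $\HH(\Lambda,B)$, where
$$
\Lambda=\tau_{\le0}\RHom_\cT(P,P),\qquad B=\tau_{\le0}\RHom_\cT(P,\sigma P).
$$

\begin{claim*}
Let $\theta_i:M_{i-1}\to M_i[1]$, for $1\le i\le m$, be morphisms in $\cT$ with $\Hom_\cT(P^\vee,\theta_i)=0$.
Then their composite $\theta:M_0\to M_m[m]$ is zero.
\end{claim*}

Suppose $\theta\ne0$.
Choose a maximal ideal $\n$ of $A$ at which $\theta$ is nonzero, and let $W$ be the fibre over $\n$.
For $x\in\n$ and $n\gg0$, Krull's intersection theorem shows that $\theta$ is not divisible by $x^n$ at $\n$.
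So $\theta$ remains nonzero at $\n$ on the fibre of $x^n:M_0\to M_0$.
Doing this successively for generators of $\n$, we find $M\in\cT_W$ and $\sigma M\to M_0$ whose composite with $\theta$ is nonzero.
By Lemma \ref{dual} and the invertibility of $v$, there is a morphism $M_m\to M$ such that the composite
$$
\varphi:\sigma M\to M_0\xrightarrow{\theta}M_m[m]\to M[m]
$$
satisfies $\Tr(v\,\partial\ch\varphi)\ne0$, where $\ch\varphi\in\HH_{-m}(\cT_W,\sigma^{-1})$.
By Lemma \ref{gamma}(1),
\begin{equation}\label{nonzero}
\langle\Theta,\partial\ch\varphi\rangle\ne0.
\end{equation}

Let $\cV$ be the category of complexes of $\CC$-vector spaces with bounded below and degreewise finite-dimensional cohomology, and put $\overline\cV=\cV/\perf\CC$.
We identify $\overline\cV$ with the category of all complexes with degreewise finite-dimensional cohomology, modulo those with bounded above cohomology.
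Our bifunctor maps $\Db(Z)\otimes\Db_W(Z)$ to $\cV$, and it takes perfect values if either argument is perfect.
So it induces $\cT\otimes\cT_W\to\overline\cV$, and we have $\partial\langle\Theta,\ch\varphi\rangle=\pm\langle\Theta,\partial\ch\varphi\rangle$.
To contradict \eqref{nonzero}, it suffices to show that $\langle\Theta,\ch\varphi\rangle\in\HH_{h+1}(\overline\cV)$ comes from $\HH_{h+1}(\cV)$.

Consider the dg $\Lambda$-modules $V(-)=\RHom_\cT(P^\vee,-)$.
By Convention \ref{conv}(2), $V(M)$ represents the value of the bifunctor at $(P,M)$ in $\overline\cV$.
Thus $\langle\Theta,\ch\varphi\rangle$ lies in the image of the map $\HH(\Lambda,B)\to\HH(\overline\cV)[m]$ defined by $V(M)$ and the $\Lambda$-linear morphism
$$
\lambda:B\otimes_\Lambda V(M)\to V(\sigma M)\xrightarrow{V(\varphi)}V(M)[m].
$$
Since $V(\theta_i)$ is zero on $H^0$, its restriction to $\tau_{\le0}V(M_{i-1})$ factors through $(\tau_{\le0}V(M_i))[1]$ in the derived category of $\Lambda$.
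Also, $B\otimes_\Lambda\tau_{\le0}V(M)$ has no cohomology in positive degrees.
Hence the restriction of $\lambda$ to it factors through $(\tau_{\le0}V(M))[m]$.
It follows that $\lambda$ descends to a morphism
$$
B\otimes_\Lambda\tau_{>0}V(M)\to(\tau_{>0}V(M))[m].
$$
The complex $\tau_{>0}V(M)$ belongs to $\cV$, and $V(M)\to\tau_{>0}V(M)$ is an isomorphism in $\overline\cV$.
So the map $\HH(\Lambda,B)\to\HH(\overline\cV)[m]$ factors through $\HH(\cV)[m]$.
This proves the claim.

Now let $M_0$ be any object of $\cT$.
As morphism groups are finitely generated over $A$, there are triangles $M_i\to G_i\to M_{i-1}\xrightarrow{\theta_i}M_i[1]$ in which $G_i\to M_{i-1}$ is a right $\add P^\vee$-approximation.
By the claim, $M_0$ is a direct summand of the fibre of $\theta$.
This fibre is an iterated extension of $G_1,G_2[1],\dots,G_m[m-1]$.
Hence $G=\bigoplus_{i=0}^{m-1}P^\vee[i]$ has the required property.

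Finally, base change to the $\n$-adic completion $\widehat A$ changes neither $\Db_W(Z)$ nor $V(M)$ for $M\in\cT_W$, and the proof of Lemma \ref{dual} applies over $\widehat A$.
The objects $M_i$ were used above only through that lemma and through the $\Lambda$-modules $V(M_i)$.
So the same proof, with the same $P$, applies to $Z\otimes_A\widehat A$.
\end{proof}

\section{Extending classes from the punctured spectrum}

This section produces the Hochschild classes needed for the lower bound.
They have to live on a blow-up of the closed point.
Such a blow-up is singular unless the singularity is isolated, so a resolution cannot be used directly.

Varieties in this section are reduced, quasi-projective and defined over $\Qb$.
Mixed Hodge modules \cite{S1} are taken on their complexifications, and $\QQ_X$ is the constant Hodge complex, which has weights $\le0$.
For a closed subset $S$ of $X$, let $\QQ_{X,S}$ be the extension by zero of $\QQ_{X\setminus S}$.
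Given a closed subset $X_0$ of $X$, we call a blow-up of $X$ {\em admissible} if its centre is supported in $X_0$.
Composites of admissible blow-ups are admissible.

\begin{lem}\label{weight}
Let $i:X_0\to X$ be a closed embedding, and let $\cA$ be a complex of mixed Hodge modules on $X_0$ of weights $\le-1$.
For every morphism $\xi:i_*\cA\to\QQ_X$ there is an admissible blow-up $\pi:X'\to X$ such that the composite $i_*\cA\to\QQ_X\to\pi_*\QQ_{X'}$ is zero.
\end{lem}

\begin{proof}
We use induction on the dimension of $U=X\setminus X_0$.
If $U$ is empty, take $X'$ empty.
Pullback preserves the weight hypothesis, so we may replace $X$ by any admissible blow-up.
In particular, we may assume that $X_0$ is the support of an invertible ideal $I$, with local generator $t$.
Let $S$ be the closure of $\Sing U$.
By induction we may assume that $\xi$ vanishes in $\QQ_S$, so that it lifts to $\xi':i_*\cA\to\QQ_{X,S}$.

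Let $X_1\to X$ be a projective log resolution of $X$ and of the ideals of $S$ and $X_0$, which is an isomorphism over $U\setminus S$.
Let $D$ be the preimage of $X_0$.
Let $H=H_1\cup\dots\cup H_r$ be the closure of the preimage of $S\cap U$, with local equations $h_1,\dots,h_r$.

{\em Step 1.}
We find an admissible blow-up $X_2\to X_1$ such that $\xi'$ vanishes in $\QQ_{X_2,H'}$, where $H'$ is the strict transform of $H$.
Blow up $\prod_j(h_j,t)$, and let $X_2$ be the functorial resolution of the result.
Let $V$ be the open subset $\Spec\cO_{X_1}[t/h_1,\dots,t/h_r]$ of the blow-up, and let $\rho:\widetilde V\to X_1$ be its preimage in $X_2$.
Then $\widetilde V$ contains the preimage of $X_1\setminus H$ and does not meet $H'$.
So it suffices to show that every morphism from the pullback of $i_*\cA$ to $\rho_!\QQ_{\widetilde V}$ is zero.
There are no nonzero morphisms from weights $\le-1$ to weights $\ge0$.
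By adjunction and duality on the smooth variety $\widetilde V$, it therefore suffices to show that $(\rho_*\QQ_{\widetilde V})|_D$ has weights $\le0$.

Let $\widetilde V_0\subset\widetilde V$ be the locus where $t$ and all the $t/h_j$ vanish.
It is proper over $D$, so $\rho_*\QQ_{\widetilde V_0}$ has weights $\le0$.
We check that $(\rho_*\QQ_{\widetilde V})|_D\to\rho_*\QQ_{\widetilde V_0}$ is an isomorphism on the stalk at each $x\in D$.
\'Etale locally, $x$ is the origin of an affine space, $t$ is a monomial, and the $h_j$ vanishing at $x$ are other coordinates.
Give the coordinates positive weights, with $t$ heavier than each $h_j$.
The resulting $\CC^*$-action contracts $V$ to the point over $x$ where all the $t/h_j$ vanish, and it lifts to $\widetilde V$.
So the preimage in $\widetilde V$ of a polydisc around $x$ has the cohomology of the fibre of $\widetilde V\to V$ over that point.
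This is the fibre of $\widetilde V_0$ over $x$, as required.

{\em Step 2.}
We descend this vanishing.
Write $X_2$ as the blow-up of $X$ along an ideal $J$ whose zero set meets $U$ in $S\cap U$.
Let $X'$ be the blow-up of $J+I^n$ for $n\gg0$, which is admissible.
The ideal $J\cO_{X'}$ is invertible on the charts where $J$ generates $J+I^n$.
Over an affine open set $\Spec B$, the remaining chart is $B'=B[J/t^n]$, and there $JB'=t^nJ'$ with $J'=(J/t^n)B'$.

Division by $t^{nk}$ in degree $k$ defines a surjection $\gr_JB\to\gr_{J'}B'$.
It is bijective after inverting $t$, and it kills every element annihilated by $t^n$.
Hence $\gr_{J'}B'$ has no $t$-torsion for $n\gg0$.
It follows that the zero set of $J'$ is the strict transform $S'$ of $S$.
It also follows that the preimage $E$ of $S'$ in the blow-up $X''$ of $J\cO_{X'}$ has no component over $X_0$.
So the morphism $X''\to X_2$ maps $E$ into $H'$, and $\xi'$ vanishes in $\QQ_{X'',E}$ by Step 1.
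As $X''\to X'$ is an isomorphism off $S'$, the direct image of $\QQ_{X'',E}$ is $\QQ_{X',S'}$.
Thus $\xi$ vanishes in $\QQ_{X'}$.
\end{proof}

Let $\DB^p_X$ be the $p$-th Du Bois complex.
It is the derived cdh-sheafification of $\Omega^p$.
It lies in degrees $\ge0$, and its zeroth cohomology sheaf is torsion-free \cite{HJ}.
It is obtained from $\QQ_X$ by the functor $\gr^F_{-p}\DR(-)[p]$, which commutes with proper direct images \cite{S1,S3}.

\begin{lem}\label{rz}
Let $X$ be the spectrum of a local ring of a variety, and let $X_0$ be its closed point.
Suppose that $\LL^p\to\DB^p$ is an isomorphism off $X_0$.
Then
$$
\varinjlim H^q(X',\LL^p_{X'})\to\varinjlim H^q(X',\DB^p_{X'})
$$
is bijective for all $q$, where $X'$ runs through the admissible blow-ups of $X$.
\end{lem}

\begin{proof}
Let $C$ be the cone of $\LL^p\to\DB^p$.
As a functor on $\QQ$-algebras it commutes with filtered colimits.
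Cohomology commutes with passage to the limit space $\varprojlim X'$, and the cohomological dimensions of the $X'$ are bounded.
So it suffices to prove $C(B)=0$ for each local ring $B$ of the limit space at a point over $X_0$.
The ideal of $X_0$ in $B$ is generated by a nonzerodivisor $t$.
Moreover, $\p=\bigcap t^nB$ is a prime ideal with $t\p=\p$, and $V=B/\p$ is a valuation ring \cite[Chapter 0, Section 8.7]{FK}.

We have $C(B)[1/t]=0$ by hypothesis.
We also have $C(V)=0$, since a valuation ring containing $\QQ$ is a filtered colimit of smooth $\QQ$-algebras by local uniformization.
Thus it is enough to prove that $C(B)\to C(V)$ is an isomorphism modulo $t$, in the derived sense.

For $\LL^p$ this holds by base change, because $t$ is a nonzerodivisor on both rings and $B/t=V/t$.
For $\DB^p$ it may be checked on the stalks of the cdh topology of $B$, which are given by henselian valuation rings $V'$ over $B$ \cite{EHIK}.
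There the map is $\Omega^p_{V'}\to\Omega^p_{V'/\q}$ with $\q=\sqrt{\p V'}$.
If $t$ is a unit in $V'$, there is nothing to prove.
If $t=0$ in $V'$, then $\q=0$.
Otherwise $\q$ is a prime ideal not containing $t$, so $t\q=\q$.
Then the argument for $\LL^p$ applies, since $\Omega^p=\LL^p$ for these valuation rings.
\end{proof}

\begin{prop}\label{class}
Let $Z$ be a divisor in a smooth variety $X$ over $\Qb$.
Let $p\ge1$ be an integer with $\alpha(Z)>p+\frac12$.
Let $\zeta$ be a generic point of the locus $\Sigma=\{\alpha_z\le p+1\}$.
Put $B=\cO_{Z,\zeta}$ and $m=\dim B-1-2p$.
Then $m\ge0$, and there exist a blow-up $Y\to\Spec B$ with centre supported at the closed point and a class in $\HH_{-m}(Y)$ whose restriction to the punctured spectrum $U$ is nonzero.
\end{prop}

\begin{proof}
We have $m\ge0$ by Remark \ref{min}(5).
Shrinking $X$, we may assume that $Z$ and $\Sigma$ are irreducible and that $Z$ has an equation $f$.
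Let $N=\dim X$ and $q=m+p$, and let $H^j_\zeta$ denote local cohomology at $\zeta$.

The complex $\QQ_Z[N-1]$ is a mixed Hodge module.
It has weights $\le N-1$, and its quotient of weight $N-1$ is the intersection complex.
So its largest submodule $\cA$ supported on $\Sigma$ has weights $\le N-2$.
Let $\QQ'$ be the cone of $\cA[1-N]\to\QQ_Z$, and put $\Omega'=\gr^F_{-p}\DR(\QQ')[p]$.
By Lemma \ref{weight}, there is a blow-up $\pi:Y\to Z$ with centre supported on $\Sigma$ such that $\QQ_Z\to\pi_*\QQ_Y$ factors through $\QQ'$.
Over $\CC$ we obtain a factorization
$$
\Omega_Z^p\to\DB_Z^p\to\Omega'\to\pi_*\DB_Y^p.
$$

\begin{claim*}
The map $H_\zeta^{q+1}(\Omega_Z^p)\to H_\zeta^{q+1}(\Omega')$ is not injective.
\end{claim*}

Up to a Tate twist, the dual of $\QQ_Z[N-1]$ is the module $\cM$ of Remark \ref{min}(4).
The dual of $\QQ'[N-1]$ is the smallest submodule $\cM'$ such that $\cM/\cM'$ is supported on $\Sigma$.
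It contains $W_{N+1}\cM$.

We first show that $\cM''=\cM'/W_{N+1}\cM$ satisfies $F_p\cM''=0$.
This holds off $\Sigma$ by Remark \ref{min}(4).
So it holds for the intermediate extension $\cM_0$ of $\cM''|_{X\setminus\Sigma}$, which has no sections supported on $\Sigma$.
As $\cM''$ has no nonzero quotient supported on $\Sigma$, it is an extension of $\cM_0$ by a quotient of $i_*\mathcal{H}^{-1}i^*\cM_0$, where $i:\Sigma\to X$.
The functor $i_*i^*$ is computed by iterated cones of maps from unipotent nearby cycles to unipotent vanishing cycles.
By the definition of their Hodge filtrations, these preserve the vanishing of $F_p$ for left $\mathcal{D}_X$-modules \cite{S1}.
Thus $F_p\cM''=0$.
Consequently $F_p\cM'=F_pW_{N+1}\cM$, and at $\zeta$ this is a proper submodule of the cyclic module $P_p$, again by Remark \ref{min}(4).

Put $C(-)=\gr_{p-N}\DR(-)$, a complex in degrees $-p,\dots,0$ for the filtered modules below.
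Consider
$$
C(\cM',F)\to C(\cM,F)\to C(\cM,P).
$$
Applying $\sHom(-,\omega_X)[p+1]$ gives maps $\Omega_Z^p\to\DB_Z^p\to\Omega'$.
For the terms with $F$ this is duality for Hodge modules; see \cite[Section 2]{CDM}.
For the term with $P$ one obtains the Koszul complex of Remark \ref{min}(5).
The map $\Omega_Z^p\to\DB_Z^p$ so obtained is an isomorphism on the smooth locus, as is the canonical one.
Both are therefore isomorphisms from the reflexive sheaf $\Omega_Z^p$ onto the torsion-free sheaf $\mathcal{H}^0\DB_Z^p$, and they differ by an automorphism of $\Omega_Z^p$.

We have $\dim\cO_{X,\zeta}=q+p+2$.
By local duality, the map of the claim is Matlis dual to the map $\mathcal{H}^0C(\cM',F)\to\mathcal{H}^0C(\cM,P)$ at $\zeta$.
The target is $\omega_X\otimes P_p/(f,\partial f)P_p$, where $(f,\partial f)$ is the ideal generated by $f$ and its partial derivatives.
This module is cyclic, and it is nonzero at the singular point $\zeta$.
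The image of the map is that of $\omega_X\otimes F_p\cM'$, which contains no generator.
So the dual map is not surjective, and the claim follows.

Hence $H^{q+1}_\zeta(\Omega_Z^p)\to H^{q+1}_\zeta(\pi_*\DB_Y^p)$ is not injective.
By flat base change this holds over $\Qb$ as well.
Replace $Y$ by its base change to $B$.
As $q\ge1$, we have $H^{q+1}_\zeta(\Omega_Z^p)=H^q(U,\Omega^p)$.
Also, $\LL^p\cong\Omega^p\cong\DB^p$ on $U$, since there $F_i\cM=P_i$ for $i\le p$.
So some nonzero element of $H^q(U,\LL^p)$ extends to $H^q(Y,\DB_Y^p)$.
By Lemma \ref{rz}, after a further admissible blow-up it extends to $H^q(Y,\LL_Y^p)$.
Cotangent complexes over $\Qb$ and over $\QQ$ agree, so this group is a direct summand of $\HH_{-m}(Y)$.
\end{proof}

\section{Lower bounds for dimensions}

In this section we convert the classes of Proposition \ref{class} into ghost morphisms.

\begin{lem}\label{twist}
Let $S$ be a local hypersurface and $G\in\Ds(S)$.
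Let $\pi:Y\to\Spec S$ be projective, with ample line bundle $\cO(1)$.
Let $\cE$ be a vector bundle on $Y$, and let $\varphi\in\Ext^m_Y(\cE,\cE)$ with $m\ge1$.
Then for $n\gg0$ the morphism $\pi_*(\varphi(n))$ is a composite of $m$ $G$-ghosts in $\Ds(S)$.
\end{lem}

\begin{proof}
Resolve $\cE$ by direct sums of very negative powers of $\cO(1)$.
Then $\varphi$ is the composite of the connecting morphisms of $m$ short exact sequences of vector bundles, followed by a map of vector bundles.
So it suffices to treat one such sequence $0\to\cE_1\to\cE_2\to\cE_3\to0$.

Let $T$ be a $2$-periodic complete resolution of $G$, and let $C_j=\mathcal{H}om(\pi^*T,\cE_j)$.
These periodic complexes have finitely many distinct terms, boundaries and cohomology sheaves.
By Serre vanishing, for $n\gg0$ and all $i$ we have
$$
\Hom_{\Ds(S)}(G,\pi_*\cE_j(n)[i])=H^0(Y,\mathcal{H}^i(C_j)(n)).
$$
The connecting maps $\mathcal{H}^i(C_3)\to\mathcal{H}^{i+1}(C_1)$ vanish, because the sequence splits locally.
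\end{proof}

The next lemma uses the Koszul object technique of \cite{BIKO}; compare \cite{Mi,Ol}.
A composite of zero ghosts means any morphism.

\begin{lem}\label{up}
Let $(S,\m)$ be a local hypersurface, $\p\ne\m$ a prime ideal, and $G\in\Ds(S)$.
If $\Ds(S_\p)$ has a nonzero composite of $n$ $G_\p$-ghosts, then $\Ds(S)$ has a nonzero composite of $n+1$ $G$-ghosts.
\end{lem}

\begin{proof}
Put $G'=G\oplus G[1]$.
By periodicity, a morphism is a $G$-ghost if $\Hom(G',-)$ kills it, and the modules $\Hom(G',-)$ are finitely generated.
So we can lift the given chain to $\Ds(S)$ and multiply its morphisms by elements outside $\p$ to make them $G$-ghosts.
Their composite $\theta:M\to M'$ is nonzero at $\p$.

Take $x\in\m\setminus\p$.
Choose $a$ such that $x^a$ kills the $x$-power torsion of $\Hom(G',M)$.
Since $x^a\theta\ne0$, we can choose $b$ with $x^a\theta\notin x^b\Hom(M,M')$.
Let $g:M''\to M$ be the fibre of $x^b:M\to M$.
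Then $x^ag$ is a $G$-ghost, and $\theta\circ x^ag\ne0$.
\end{proof}

\begin{prop}\label{lower}
Let $Z$ be a $d$-dimensional divisor in a smooth complex variety $X$.
Let $z\in Z$ be a closed point with $p+\frac12<\alpha_z(Z)\le p+1$, where $p\ge1$ is an integer.
Let $\cO_{Z,z}\to S$ be a flat local homomorphism to a $d$-dimensional local hypersurface.
Then $\dim\Ds(S)\ge d-1-2p$.
\end{prop}

\begin{proof}
Shrinking $X$, we may assume that it is affine and that $\alpha(Z)=\alpha_z(Z)$.
Let $\zeta$ be the generic point of a component of $\{\alpha\le p+1\}$ through $z$, and let $e$ be its codimension in $Z$.
Let $\p$ be a prime ideal of $S$ minimal over the extension of $\zeta$.
It has height $e$.
Put $m=e-1-2p$.

Spread out $Z\subset X$ to a divisor $\mathcal{Z}$ in a smooth family over a smooth $\Qb$-variety, so that $Z$ is a base change of the generic fibre.
By Remark \ref{min}(2), after shrinking, the minimal exponents of $\mathcal{Z}$ agree with those of the fibres, and $\alpha(\mathcal{Z})>p+\frac12$.
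Then $\zeta$ maps to a generic point of the locus $\{\alpha\le p+1\}$ of $\mathcal{Z}$.
The local ring $B$ of $\mathcal{Z}$ at that point has dimension $e$, and $B\to S_\p$ is flat and local.
In particular, $m\ge0$ by Proposition \ref{class}.

Fix $G\in\Ds(S)$.
We show that $\Ds(S_\p)$ has a nonzero composite of $m$ $G_\p$-ghosts.
For $m=0$ this holds because $S_\p$ is not regular.
Let $m\ge1$.
Propositions \ref{class} and \ref{real} give a blow-up $\pi:Y\to\Spec B$, a vector bundle $\cE$ and $\varphi\in\Ext_Y^m(\cE,\cE)$ with $\ch(\varphi|_U)\ne0$, where $U$ is the punctured spectrum.
Over $U$ the morphism $\pi$ is an isomorphism and $\cO_Y(1)$ is trivial.
So $\psi=\pi_*(\varphi(n))$ restricts to $\varphi|_U$ for every $n$.

If $\psi$ factored through a perfect complex, then by cyclicity $\ch(\varphi|_U)$ would be the restriction of a class in $\HH_{-m}(B)=0$.
Hence $\psi\ne0$ in $\Ds(B)$.
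By faithful flatness, $\psi\otimes_BS_\p\ne0$ in $\Ds(S_\p)$.
For $n\gg0$ this morphism is a composite of $m$ $G_\p$-ghosts, by Lemma \ref{twist}.

Now apply Lemma \ref{up} along a chain of prime ideals of length $d-e$ from $\p$ to the maximal ideal.
This gives a nonzero composite of $m+d-e=d-1-2p$ $G$-ghosts in $\Ds(S)$.
The ghost lemma finishes the proof.
\end{proof}

\section{Dimensions of $\Ds(Z)$ and $\CM(R)$}

We now match the two bounds by adding squares to the equation.
The following result contains Theorem \ref{1.3}.

\begin{thm}\label{main}
Let $X$ be a smooth complex variety of dimension $N$, projective over a finitely generated $\CC$-algebra $A$.
Let $Z\subset X$ be a singular effective divisor.
Define $Z'$ and $\alpha$ in one of the following ways.
\begin{enumerate}[\rm(a)]
\item
$Z'=Z$ and $\alpha=\alpha(Z)$.
\item
$Z'$ is the base change of $Z$ to the localization or completion of $A$ at a maximal ideal $\n$ over which $Z$ has a singular point, and $\alpha$ is the minimum of $\alpha_z(Z)$ over the closed points $z$ above $\n$.
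\end{enumerate}
Put $n=\lfloor N-2\alpha\rfloor$.
Then $\dim\Ds(Z')=n$, and $\Ds(Z')=|G|_{n+1}$ for some object $G$.
\end{thm}

\begin{proof}
In case (b) we may shrink $\Spec A$ so that $\alpha=\alpha(Z)$, by properness and Remark \ref{min}(1).
The constructions below are then to be base changed from $A$.
Note that $n=N-\lceil2\alpha\rceil\ge0$.

We begin with the upper bound, and first reduce to the case where $\cO_X(Z)$ is a square.
Write $\cO_X(Z)=L_1\otimes L_2^{-2}$, where $L_1$ is the pullback of $\cO(1)$ along a morphism $X\to\PP^a$.
Let $X_1\to X$ be the pullback of a general $\mathrm{GL}_{a+1}$-translate of the coordinatewise squaring map of $\PP^a$.
The total space of the family of these pullbacks over $\mathrm{GL}_{a+1}$ is smooth over $X$.
So $X_1$ is smooth, and the preimage $Z_1$ of $Z$ has the same minimal exponent by Remark \ref{min}(2).
The morphism $Z_1\to Z$ is finite and flat, and the trace splits $\cO_Z$ off the direct image of $\cO_{Z_1}$.
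Hence the direct image $\Ds(Z_1)\to\Ds(Z)$ is dense.
We may therefore assume that $Z$ is the divisor of a section $w$ of $\cL^2$.

Choose $r\ge1$ and $p\ge0$ with $\lceil2\alpha\rceil+r=2p+3$.
Let $Z_2$ be the divisor $w+y_1^2+\dots+y_r^2=0$ in the total space of $\cL^{\oplus r}$.
Let $\overline Z_2$ be its closure $wy_0^2+y_1^2+\dots+y_r^2=0$ in the projective completion of this bundle.
Then $\overline Z_2$ is projective over $A$ and smooth along $y_0=0$.
It has dimension $N+r-1$ and minimal exponent $\alpha+r/2>p+1$.
Proposition \ref{upper} applies with
$$
m=(N+r-1)-1-2p=n+1.
$$
The restriction functors $\Ds(\overline Z_2)\to\Ds(Z_2)\to\Ds(Z)$ are dense, the second by Lemma \ref{kn}.
Hence $\Ds(Z')=|G|_{n+1}$ for some $G$.

For the lower bound, take a closed point $z$ of $Z'$ with $\alpha_z(Z)=\alpha$.
Choose $r\ge0$ and $p\ge1$ with $\lceil2\alpha\rceil+r=2p+2$.
Let $S$ be the local hypersurface obtained by adding $r$ squares to an equation of $\cO_{Z',z}$.
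Localization and Lemma \ref{kn} give dense functors $\Ds(Z')\to\Ds(\cO_{Z',z})\to\Ds(S)$.
We have $p+\frac12<\alpha+r/2\le p+1$.
So Proposition \ref{lower} yields
$$
\dim\Ds(Z')\ge\dim\Ds(S)\ge(N+r-1)-1-2p=n.
$$
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.1}]
Let $X=\PP^{c-1}\times\Spec Q$, which has dimension $N=d+2c-1$.
Let $Z\subset X$ be the divisor $\sum t_if_i=0$.
In the local cases, let $Z'$ be its base change to the corresponding localization or completion of $Q$; otherwise let $Z'=Z$.
The theorems of Buchweitz \cite{B} and Orlov \cite[Theorem 2.1]{O2} give equivalences $\lCM(R)\cong\Ds(R)\cong\Ds(Z')$.
By \cite[Theorem 1.1]{CDMO}, the minimal exponent of $R$ is the number $\alpha$ of Theorem \ref{main}.
So $\dim\lCM(R)=n$, where $n=\lfloor d+2c-1-2\alpha\rfloor$, and $\lCM(R)=|G|_{n+1}$ for some maximal Cohen--Macaulay module $G$.

Up to projective summands, triangles in $\lCM(R)$ come from short exact sequences in $\CM(R)$, and direct summands come from direct summands.
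Hence $\CM(R)=[G]_{n+1}$, and we get $\radi\CM(R)\le\dim\CM(R)\le n$.
Conversely, if $\CM(R)\subseteq[G']_{k+1}$ for a module $G'$, then $\Ds(R)=\langle G'\rangle_{k+1}$, so $k\ge n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{1.2}]
The ring $R$ has $k$-rational singularities if and only if $\alpha>c+k$ \cite[Theorem 1.1]{CDM}.
This inequality is equivalent to $\lfloor d+2c-1-2\alpha\rfloor\le d-2k-2$.
\end{proof}

\begin{ex}
(1) The generic $n\times n$ determinant, with $n\ge2$, has Bernstein--Sato polynomial $(s+1)\cdots(s+n)$.
So $\alpha=2$, and the dimension is $n^2-4$.\\
(2) For $\CC[[x_1,\dots,x_n]]/(x_1\cdots x_n)$ with $n\ge2$, one has $\alpha=1$, and the dimension is $n-2$.\\
(3) For $\CC[x_1,\dots,x_c]/(x_1^{e_1},\dots,x_c^{e_c})$ with all $e_i\ge2$, the Thom--Sebastiani theorem \cite{S2}, applied on the charts of $\PP^{c-1}$, gives $\alpha=\sum1/e_i$.
The dimension is $\lfloor2c-1-2\sum1/e_i\rfloor$.
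It ranges from the lower bound $c-1$ of \cite{BIKO} up to $2c-2$.\\
(4) For $\CC[[x,y]]/(x^2y)$ one has $\alpha=1/2$, and the dimension is $1$.
This agrees with the computation in \cite{DT} for hypersurfaces of countable representation type.
\end{ex}

\end{document}
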